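\documentclass[a4paper,11pt]{article}
\usepackage{geometry,amsmath,amssymb,amsthm,mathrsfs,parskip}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{remark}[theorem]{Remark}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\p}{\mathbb{P}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\sC}{\mathscr{C}}
\newcommand{\sK}{\mathscr{K}}
\newcommand{\trel}{t_{\rm rel}}
\newcommand{\tmix}{t_{\rm mix}}
\newcommand{\diam}{\operatorname{diam}}
\newcommand{\cut}{\operatorname{cut}}

\begin{document}

\begin{center}
{\LARGE Relaxation of the Giant Component\\[0.4em] on Finite Transitive Graphs}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\begin{abstract}
Random walk on a supercritical percolation cluster is expected to behave like random walk on the underlying graph. We prove this for the relaxation time of the giant component on finite vertex-transitive graphs of bounded degree, throughout the supercritical phase. If the graph has $N$ vertices and diameter at most $N/\log^\alpha N$, then the giant and the graph have relaxation times of the same order, up to an additive polylogarithmic term. With no condition on the diameter, their relaxation and mixing times agree up to a polylogarithmic factor.

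Cheeger's inequality is not accurate enough for the first statement. Instead we give every edge of the graph a small conductance, and prove a differential inequality which exchanges this conductance for a small increase in the percolation parameter. The upper bound survives the addition of an arbitrary independent network, since, as in \cite{Fer}, further edges can only speed up a symmetric walk.
\end{abstract}

\section{Introduction}

On large scales, a supercritical percolation cluster should resemble the graph from which it was sampled. Pete \cite{Pete} records the general question of whether the main properties of random walk on a transitive graph, finite or infinite, survive supercritical percolation. On a finite graph the first such property is the speed of convergence to equilibrium.

\begin{definition}[VSRW]
For a finite graph $H$, write $L_H$ for its Laplacian and
\[
\cE_H(f)=\langle f,L_Hf\rangle=\sum_{xy\in E(H)}(f(x)-f(y))^2 .
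\]
The variable speed random walk has generator $-L_H$. For connected $H$, its relaxation time $\trel(H)$ is the reciprocal of the least positive eigenvalue of $L_H$, and $\tmix(H)$ is its total variation mixing time at threshold $1/e$.
\end{definition}

When degrees are bounded, $\trel$ is comparable to the relaxation time of the lazy simple random walk.

Throughout, $G=(V,E)$ is a connected, simple, vertex-transitive graph of degree $d$ on $N$ vertices. We write $G_p$ for Bernoulli bond percolation on $G$ and $\sC_{\max}$ for its largest cluster.\begin{definition}[Supercritical parameter, \cite{EH}]
The parameter $p\in[0,1]$ is \emph{$\epsilon$-supercritical} if $G_{(1-\epsilon)p}$ has a cluster of at least $\epsilon N$ vertices with probability at least $\epsilon$.
\end{definition}

We fix $d$ and $\epsilon\in(0,\frac12)$, assume that $p$ is $\epsilon$-supercritical, and let $N\to\infty$. Positive constants $c,C$ depend only on $d$ and $\epsilon$. ``With high probability'' means with probability tending to $1$, uniformly in all other choices. We write $X=\Theta^{\log N}_{\p}(Y)$ if $Y\log^{-C}N\le X\le Y\log^CN$ with high probability.

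In this generality the following is known about the giant.

\begin{theorem}[{\cite[Theorems 1.2 and 2.1]{EH}}]\label{thm_EH}
The second largest cluster of $G_p$ has $o(N)$ vertices with high probability. There is $\tau=\tau(\epsilon)>0$ such that, for large $N$, any two vertices are connected in $G_{(1-\epsilon)p}$ with probability at least $\tau$.
\end{theorem}

Random walk on the giant has been understood one family at a time. For boxes of $\mathbb{Z}^k$ the mixing time has the diffusive order \cite{BM,MR,Pete}, and for the complete graph it has order $\log^2N$ \cite{FR,BKW}. There are also results for spectral expanders of large degree \cite{DK} and for the hypercube \cite{ADLZ}; see \cite{DKKM} for recent work on expanding hosts. To our knowledge, no bound even to within a polylogarithmic factor was known for a general transitive graph of bounded degree.

For \emph{infinite} transitive graphs, supercritical sharpness \cite{DERST} and anchored isoperimetry \cite{DLRSV} were proved very recently. We use the methods of both papers. They control cuts, however, and cuts determine the relaxation time only up to the square lost in Cheeger's inequality.

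\subsection{Main results}

Our first theorem identifies the order of the relaxation time whenever that of $G$ exceeds a fixed power of $\log N$.

\begin{theorem}\label{thm_main}
There is $\alpha=\alpha(d)$ such that, if $\diam G\le N/\log^\alpha N$, then with high probability
\[
c\,\trel(G)\le \trel(\sC_{\max})\le C\left(\trel(G)+\log^\alpha N\right).
\]
The lower bound holds without the condition on the diameter.
\end{theorem}

The condition excludes only graphs which are almost one-dimensional. It has the same form as the condition under which \cite{HT} shows that there is a supercritical phase with $p$ bounded away from $1$.

The upper bound needs the percolation only as one layer of the network.

\begin{theorem}\label{thm_layer}
Suppose $\diam G\le N/\log^\alpha N$, and let $\Gamma$ be any graph on $V$ which is deterministic or independent of $G_p$. With high probability, the largest component of $G_p\cup\Gamma$ has relaxation time at most $C(\trel(G)+\log^\alpha N)$.
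\end{theorem}

Nothing is assumed about the degrees of $\Gamma$. The theorem therefore covers every random graph on $V$ with independent edges in which each edge of $G$ has probability at least $p$, including scale-free and small world networks built over $G$.

If we allow polylogarithmic factors, no geometric condition remains.

\begin{corollary}\label{cor_all}
For every $G$,
\[
\trel(\sC_{\max})=\Theta^{\log N}_{\p}(\trel(G))
\quad\text{and}\quad
\tmix(\sC_{\max})=\Theta^{\log N}_{\p}(\tmix(G)).
\]
\end{corollary}

\begin{remark}[The polylogarithmic term]
We have not optimised $\alpha$. On expanders, Proposition \ref{prop_cuts}(ii) and Cheeger's inequality give $\trel(\sC_{\max})\le C\log^2N$. This is the order for the Erd\H{o}s--R\'enyi giant, where it is produced by long bare paths. We do not determine the best additive term in general, or the exact order of the mixing time.
\end{remark}

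\begin{remark}[Origins of the argument]
Fernley \cite{Fer} bounds the VSRW mixing time of a scale-free giant in three moves. He finds a sparser homogeneous core, attaches the other vertices to it in small pieces, and uses the fact that adding edges to a symmetric generator cannot slow relaxation. We use the last of these to add $\Gamma$ in Theorem \ref{thm_layer}, but we have no core that is already known to mix quickly. We work with $G_p$ together with a weak copy of $G$, and our main task is to make that copy weak enough to be discarded. This is done in Section \ref{sec_background}, by a differential inequality in the spirit of \cite{AG,DGRSY}.

Section \ref{sec_cuts} adapts known arguments to finite graphs. Lemma \ref{lem_touch} is the exploration of \cite{DERST}. The use of important cuts with Harris' inequality and thinning in Proposition \ref{prop_key} is from \cite{DLRSV}, whose encoding algorithm we replace by the halving argument of Clarkson and Shor \cite{CS}. Lemma \ref{lem_connect} combines a threshold theorem with the two-ghost inequality, as is done in \cite{EH2}.
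\end{remark}

\section{Cuts in the Network}\label{sec_cuts}

Put $q=(1-\epsilon)p$, $\eta=\epsilon/(14d)$ and $\kappa=\min\{1/(2d),\epsilon/2\}$. If $q<1/(2d)$, counting paths bounds the expected cluster size in $G_q$ by $2$. So for large $N$ we have $q\ge1/(2d)$, and hence
\[
q+7\eta\le p,\qquad [q,q+6\eta]\subset[\kappa,1-\kappa].
\]

Write $\partial_HS$ for the edge boundary of $S$ in $H$, with $\partial=\partial_G$, and $e(A,K)$ for the number of edges of $G$ between $A$ and $K$. Distances and balls $B_r(v)$ refer to $G$, and $|B_r|$ is the volume of a ball. The Cheeger constant $h(H)$ is the minimum of $|\partial_HS|/|S|$ over nonempty sets with at most half of the vertices. Define
\[
\cut(A,R)=\min\{|\partial S|:A\subset S\subset V\setminus R\},\qquad
\Phi(k)=\min\{|\partial S|: k\wedge\tfrac N3\le|S|\le\tfrac N2\}.
\]
Then $\cut(A,R)\ge\Phi(|A|\wedge|R|)$ for disjoint nonempty sets.

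We need two consequences of transitivity. The first is the inequality of \cite{CSC}: for $r\ge1$,
\begin{equation}\label{eq_csc}
|\partial S|\ge \frac{|S|}{4r}\qquad\text{whenever }|B_r|\ge2|S|.
\end{equation}
To see this, join each vertex to a uniform point of its $r$-ball by a uniform geodesic. Each edge is used at most $r+1$ times on average, and each path from $S$ leaves $S$ with probability at least $\frac12$. In particular,
\begin{equation}\label{eq_diam}
h(G)\ge \frac1{4\diam G},\qquad \Phi(k)\ge \frac{k\,h(G)}3\quad(k\le N).
\end{equation}
The second is
\begin{equation}\label{eq_double}
\Phi(5k/3)\le2\Phi(k).
\end{equation}
Indeed, if $|S|<N/3$, then the image of $S$ under a uniform automorphism meets $S$ in at most $|S|/3$ vertices on average. For a suitable image, either its union with $S$ or the complement of that union is admissible for $\Phi(5|S|/3)$.

The next two lemmas are proved in the Appendix. Set $\theta=\tau/4$.

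\begin{lemma}\label{lem_connect}
For every $\delta>0$ there is $r=r(\delta,d,\epsilon)$ with the following property. If $U,W\subset V$ each have at least $r$ vertices, then with probability at least $1-\delta$ some cluster of $G_{q+\eta}$ contains at least $\theta|U|$ vertices of $U$ and at least $\theta|W|$ vertices of $W$.
\end{lemma}

\begin{lemma}\label{lem_touch}
There is $b=b(d,\epsilon)$ such that the following holds for $a\in[q+\eta,q+4\eta]$ and integers $t\ge1$. Let $A,R$ be disjoint with $\cut(A,R)\ge bt$. In $G-A$, take independent percolations: $\omega_0$ with parameter $a$ on the edges not meeting $R$, and $\xi,\zeta$ with parameter $\eta$ on all edges. The set $K$ of vertices joined to $R$ by their union satisfies
\[
\p(e(A,K)\ge t)\ge e^{-\eta t/4}.
\]
\end{lemma}

\begin{definition}[Layered graph]
Fix $a\in[q+\eta,q+4\eta]$ and a graph $\Gamma$ on $V$. Let $\omega_0,\xi,\zeta,\sigma$ be independent percolations on $G$ with parameters $a,\eta,\eta,\eta$, and put
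\[
\omega_1=\omega_0\cup\xi\cup\zeta,\qquad H=\omega_1\cup\sigma\cup\Gamma.
\]
The \emph{core} $\sC_0$ is a largest cluster of $\omega_0$, and $\sK$ is the component of $H$ containing it.
\end{definition}

If $p'\ge a+3\eta$ then $G_{p'}\cup\Gamma$ is a layered graph, after we move an independent percolation into $\Gamma$ and condition on it. All estimates in this section are uniform in $a$ and $\Gamma$.

Given $X,Y\subset V$, call a set $A\supset X$ \emph{rooted} if every component of $H[A]$ meets $X$. For $A$ disjoint from $Y$, let $R_A$ be the set of vertices joined to $Y$ by $\omega_0$ in $G-A$.

\begin{proposition}\label{prop_key}
For nonempty $X,Y\subset V$ and integers $j\ge0$ and $t\ge1$,
\[
\p\big(\exists\text{ rooted }A\subset V\setminus Y:\ |\partial_HA|\le j,\ \cut(A,R_A)\ge bt\big)\le C^je^{-\eta t/4}.
\]
\end{proposition}

\begin{proof}
A rooted set $A\subset V\setminus K$ is \emph{important} for $K$ if every strictly larger rooted subset of $V\setminus K$ has strictly larger boundary in $H$. We use three deterministic facts.

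\begin{itemize}
\item[(a)] At most $4^j$ important sets have $|\partial_HA|\le j$. This is the bound on important cuts, \cite[Theorem 8.11]{Cygan}.
\item[(b)] A rooted set $A\subset V\setminus K$ is important if and only if, for each $H$-neighbour $v\notin A\cup K$ of $A$, there are $|\partial_HA|+1$ edge-disjoint paths from $A\cup\{v\}$ to $K$. This follows from Menger's theorem, since discarding the components of a set which miss $X$ only removes boundary edges. Hence importance is preserved by adding edges not meeting $A$, and by enlarging $K$ within $V\setminus A$.
\item[(c)] If $A$ is important and $|\partial_HA|\le j$, then the paths in (b) can be chosen to use at most $2j$ edges meeting $K$ in total. Indeed, by (b) the minimum cut from $A$ to $K$ is $|\partial_HA|$. Take a maximum integer flow, and one augmenting path for each of the at most $j$ vertices $v$. Each flow path and each augmenting path uses one edge meeting $K$.
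\end{itemize}

Define $K_A$ like $R_A$, with $\omega_1$ in place of $\omega_0$. For a fixed set $A$ with $X\subset A\subset V\setminus Y$, consider the events
\begin{align*}
I_A&=\{A\text{ is rooted and important for }K_A,\ |\partial_HA|\le j\},\\
J_A&=\{\cut(A,R_A)\ge bt\},\qquad T_A=\{e(A,K_A)\ge t\},\qquad O_A=\{\omega_1\cap\partial A=\emptyset\}.
\end{align*}
If $A'$ is a set as in the statement, enlarge it within $V\setminus K_{A'}$ to an important set $A$ without increasing its boundary. Then $K_A=K_{A'}$ and $R_A=R_{A'}$, so $I_A\cap J_A$ occurs. It therefore suffices to bound $\sum_A\p(I_A\cap J_A)$.

Condition on all layers on the edges meeting $A$, and on $R_A$ together with the states in $\omega_0$ of the edges meeting it. The remaining variables are independent. Both $T_A$ and, by (b), $I_A$ are increasing in them. Harris' inequality and Lemma \ref{lem_touch} give
\[
\p(I_A\cap T_A)\ge e^{-\eta t/4}\,\p(I_A\cap J_A).
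\]
The event $I_A\cap T_A$ depends on the layers on $\partial A$ only through $H$, and on this event at most $j$ edges of $\partial A$ are in $H$. Given $H\cap\partial A$, each of these edges is independently absent from $\omega_1$ with probability at least $\kappa\eta$. So
\[
\p(I_A\cap T_A\cap O_A)\ge(\kappa\eta)^j\,\p(I_A\cap T_A).
\]
On $O_A$, the set $K_A$ equals the union $K$ of the $\omega_1$-clusters meeting $Y$. Let $\mathcal I$ be the family of sets important for $K$ with $|\partial_HA|\le j$. We have shown
\begin{equation}\label{eq_first}
\sum_A\p(I_A\cap J_A)\le e^{\eta t/4}(\kappa\eta)^{-j}\,\E\,\#\{A\in\mathcal I:e(A,K)\ge t\}.
\end{equation}

Now condition on $\omega_1$, and on $\sigma$ outside $\partial K$. Write $\p_u$ for the law under which the edges of $\partial K$ lie in $\sigma$ independently with probability $u$. Fix $A$ with $e(A,K)\ge t$, and let $F$ be the set of edges of $G$ between $A$ and $K$ which are not in $\Gamma$.

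On $\{A\in\mathcal I\}$, at most $j$ edges of $F$ are in $\sigma$ and at least $t-j$ are not. Any such outcome on $F$ is at most $2^je^{-\eta(t-j)/2}$ times as likely under $\p_\eta$ as under $\p_{\eta/2}$. Given the outcome on $F$, delete each other edge of $\sigma\cap\partial K$ with probability $\frac12$. By (c), the event $\{A\in\mathcal I\}$ survives with probability at least $4^{-j}$. Hence
\[
\p_\eta(A\in\mathcal I)\le 16^je^{-\eta t/2}\,\p_{\eta/2}(A\in\mathcal I).
\]
Summing over $A$ and using (a), the expectation in \eqref{eq_first} is at most $64^je^{-\eta t/2}$.
\end{proof}

For a large constant $C_*=C_*(d,\epsilon)$, define
\[
k_*=\max\{k\le N:\Phi(k)\le C_*\log N\}.
\]
By \eqref{eq_diam}, $k_*\le C\diam G\cdot\log N$.

\begin{proposition}\label{prop_cuts}
Let $H$ be a layered graph.
\begin{itemize}
\item[(i)] Let $\sC(X)$ be the union of the components of $H$ meeting $X$. For positive integers with $km\le N/2$,
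\[
\p(k\le|\sC(X)|\le m)\le Ce^{-c\Phi(k)}.
\]
\item[(ii)] With high probability $|\sC_0|\ge\theta N$, every component other than $\sK$ has at most $k_*$ vertices, and $h(\sK)\ge c\min\{h(G),1/k_*\}$.
\item[(iii)] With high probability, every $A\subset\sK$ has $\cut(A,\sC_0\setminus A)\le C|\partial_HA|\log N$.
\end{itemize}
\end{proposition}

\begin{proof}
(i) On this event, an independent uniform $k$-set $Y$ misses $A=\sC(X)$ with probability at least $\frac12$, and then $\cut(A,R_A)\ge\Phi(k)$. Apply Proposition \ref{prop_key} with $j=0$.

(ii) The bound on $|\sC_0|$ is Lemma \ref{lem_connect} with $U=W=V$. Fix $x\in V$ and $k>k_*$, and put $j=\lfloor c_*\Phi(k)\rfloor$ for a small constant $c_*$. Suppose that an $H$-connected set $A\ni x$ of size $k$ has $|\partial_HA|\le j$ and $|\sC_0\setminus A|\ge\theta N/2$.

The set $W=\sC_0\setminus A$ splits into at most $j+1$ components of $\omega_0[W]$, of relative sizes $w_i$. Let $Y$ consist of $j+1$ independent uniform vertices. They all lie in $W$ with probability at least $(\theta/2)^{j+1}$. Given this, the expected proportion of $W$ in components missed by $Y$ is $\sum_iw_i(1-w_i)^{j+1}\le1/e$. So with conditional probability at least $\frac12$ we have $|R_A|\ge\theta N/8$, and then $\cut(A,R_A)\ge c\Phi(k)$ by \eqref{eq_double}.

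Proposition \ref{prop_key} with $X=\{x\}$ now bounds the probability that such an $A$ exists by $C^{j+1}e^{-c\Phi(k)}$. This is at most $N^{-3}$ for $c_*$ small and $C_*$ large. By a union bound, with high probability
\begin{equation}\label{eq_iso}
|\partial_HA|>c_*\Phi(|A|)\quad\text{for all $H$-connected $A$ with }|A|>k_*,\ |\sC_0\setminus A|\ge\theta N/2 .
\end{equation}
In particular the other components have at most $k_*$ vertices.

The ratio $|\partial_HA|/(|A|\,|\sK\setminus A|)$ is minimised by a partition of $\sK$ into two connected sets, because some component of either side always does at least as well as that side. One of the two sets, say $A$, misses half of the core. By \eqref{eq_iso} and \eqref{eq_diam} if $|A|>k_*$, and trivially otherwise, $|\partial_HA|\ge c\min\{h(G),1/k_*\}|A|$. This bounds the minimal ratio, and hence $h(\sK)$, as claimed.

(iii) We may assume that $A$ and $\sC_0\setminus A$ are nonempty, so that $j=|\partial_HA|\ge1$. Then $H[A]$ and $\omega_0[\sC_0\setminus A]$ each have at most $j$ components. Choosing a vertex in each gives sets $X$ and $Y$ for which $A$ is rooted and $R_A\supset\sC_0\setminus A$. There are at most $N^{2j}$ choices of $(X,Y)$. Apply Proposition \ref{prop_key} with $t=\lceil C'j\log N\rceil$ for a large constant $C'$, and sum over $X$, $Y$ and $j$.
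\end{proof}

\section{Markov Chains}

We recall some standard bounds for a connected graph $H$ with at most $N$ vertices and bounded degrees; see \cite{AF,SC}. They are
\begin{equation}\label{eq_standard}
\trel(H)\le C h(H)^{-2},\qquad c\,\trel(H)\le\tmix(H)\le C\,\trel(H)\log N .
\end{equation}
We also have $\diam G\le C\sqrt{\trel(G)}\log N$ by \cite{AM}.

Small clusters will be attached to their surroundings by the following operation. To \emph{flatten} a function on a set is to replace its values there by its value at one point of the set.

\begin{lemma}\label{lem_flat}
If $F$ is obtained by flattening $g$ on disjoint $G$-connected sets, each of size at most $k$, then
\[
\|F-g\|^2\le k^2\cE_G(g)\quad\text{and}\quad\cE_G(F)\le Ck^2\cE_G(g).
\]
\end{lemma}

\begin{proof}
For the first bound use Cauchy--Schwarz along paths inside each set. For the second use $\cE_G(u)\le2d\|u\|^2$ with $u=F-g$.
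\end{proof}

The next lemma, proved in the Appendix, isolates the graphs for which Cheeger's inequality is not already enough.

\begin{lemma}\label{lem_dich}
If $\alpha=\alpha(d)$ is large enough, $\diam G\le N/\log^\alpha N$ and $N$ is large, then at least one of the following holds:
\begin{itemize}
\item[(A)] $\trel(G)\ge c(\diam G)^2$ and $k_*\le\diam G+\log^8N$;
\item[(B)] $|B_r|\ge cr^{60}$ for all $1\le r\le\diam G$.
\end{itemize}
\end{lemma}

Under (B), inequality \eqref{eq_csc} gives $|\partial S|\ge c|S|^{59/60}$ for $|S|\le N/2$. Consequently, for large $N$,
\begin{equation}\label{eq_B}
\Phi(k)\ge ck^{59/60}\quad(k\le N),\qquad k_*\le\log^2N,\qquad\trel(G)\le CN^{1/30}.
\end{equation}
This isoperimetric inequality implies a Nash inequality of dimension $60$ \cite{SC}, and so
\begin{equation}\label{eq_heat}
\left|e^{-tL_G}(x,y)-1/N\right|\le Ct^{-30}\qquad(x,y\in V,\ t>0).
\end{equation}

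\subsection{Relaxation Time with a Weak Background}\label{sec_background}

In this subsection we assume (B), take $\alpha\ge2$, and put
\[
T=\trel(G)+\log^\alpha N,\qquad s_*=T^{-3/4}.
\]
For a configuration $\omega$ and $s\in(0,1]$, let $L=L_\omega+sL_G$. We write $L^{-1}$ for its inverse on functions of mean zero, extended by zero on constants. For an oriented edge $e=xy$, put $b_e=\delta_x-\delta_y$ and $\nabla_ef=\langle b_e,f\rangle$.

The trivial bound is $\|L^{-1}\|\le T/s$. The percolation removes the factor $1/s$.

\begin{theorem}\label{thm_background}
With high probability, $\|(L_{G_p}+s_*L_G)^{-1}\|\le CT$.
\end{theorem}

The proof has three parts.
\begin{itemize}
\item The energy carried by the background is bounded by differences of potential between nearby large clusters, apart from a negligible contribution of rare regions.
\item Opening a short path between two large clusters is much more effective than the background there. So we can lower $s$ at a summable cost in the percolation parameter, which bounds $\E L^{-1}$.
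\item After smoothing, the matrix $L^{-1}$ is concentrated in operator norm.
\end{itemize}

Fix a unit vector $\varphi$ of mean zero, and define
\[
f=L^{-1}\varphi,\qquad Z(\omega)=\langle\varphi,f\rangle=\max_u\{2\langle\varphi,u\rangle-\langle u,Lu\rangle\}.
\]
Let $z(p',s)=\E Z(G_{p'})$ and $\Delta_e=Z(\omega\setminus e)-Z(\omega\cup e)\ge0$. Then
\[
-\partial_sz=\E\,\cE_G(f),\qquad-\partial_{p'}z=\sum_{e\in E}\E\Delta_e .
\]

\begin{lemma}\label{lem_diff}
There is $s_0=s_0(d,\epsilon)>0$ such that, for $s\in[s_*,s_0]$ and $p'\in[q+4\eta,q+5\eta]$,
\[
-\partial_sz\le-s^{-7/8}\,\partial_{p'}z+s^{-17/8}.
\]
\end{lemma}

\begin{proof}
For a small constant $\delta$, set
\[
\ell=\lceil\delta\log(1/s)\rceil,\qquad k=|B_\ell|,\qquad m=\lceil s^{-1/2}\rceil .
\]
We will meet finitely many factors of the form $C^\ell$, with $C$ independent of $\delta$, and $k$ is one of them. We choose $\delta$, and then $s_0$, so small that all these factors and the products of them that occur are at most $\frac12s^{-1/8}$. In particular $k<m$, and \eqref{eq_B} gives $k^2m\le N/2$ and $\ell<\diam G$.

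Call a vertex \emph{large} if its cluster in $\omega=G_{p'}$ has at least $m$ vertices. Call $v$ \emph{poor} if $B_\ell(v)$ contains no large vertex, or if the size of its cluster lies in $[k,m)$. Apply Proposition \ref{prop_cuts}(i), with $a=q+\eta$, to $X=B_\ell(v)$ and to $X=\{v\}$. Since $\Phi(k)\ge c\ell^2$, decreasing $s_0$ gives
\begin{equation}\label{eq_poor}
\p(v\text{ is poor})\le Ce^{-c\ell^2}\le s^4 .
\end{equation}

\textbf{Step 1: attaching the small clusters.} Put $\hat v=v$ if $v$ is poor, and otherwise let $\hat v$ be a nearest large vertex. Let $g(v)=f(\hat v)$, and obtain $F$ by flattening $g$ on each cluster of size less than $k$. On all other clusters $F=f$. It follows that $\langle f-F,L_\omega f\rangle\ge0$. Testing $Lf=\varphi$ against $f-F$ therefore gives
\[
s\,\cE_G(f)\le s\,\cE_G(F)+2\|f-F\| .
\]
As $\hat v\in B_\ell(v)$, we have $\|f-g\|^2\le\ell k\,\cE_G(f)$. Lemma \ref{lem_flat} then yields
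\[
\|f-F\|^2\le C^\ell\cE_G(f),\qquad\cE_G(F)\le C^\ell\cE_G(g).
\]
The first of these gives $2\|f-F\|\le\frac s2\cE_G(f)+C^\ell/s$. Splitting the edges in $\cE_G(g)$ according to whether they have a poor endpoint, we obtain
\begin{equation}\label{eq_split}
\cE_G(f)\le C^\ell\left(S_1+S_2+s^{-2}\right),
\end{equation}
where
\[
S_1=\sum_{\substack{x,y\text{ large}\\ \operatorname{dist}(x,y)\le2\ell+1}}(f(x)-f(y))^2,\qquad
S_2=\sum_{v\text{ poor}}\ \sum_{e\subset B_{\ell+1}(v)}(\nabla_ef)^2 .
\]

\textbf{Step 2: opening a path.} Suppose $x$ is large, and let $U\ni x$ be an $\omega$-connected set of $m$ vertices. For any function $u$, write $u_U$ and $u_V$ for its averages over $U$ and $V$. Then $(u(x)-u_U)^2\le m\,\cE_\omega(u)$. With $\mu=\mathbf 1_U/m-1/N$, inequality \eqref{eq_heat} gives
\[
\langle\mu,L_G^{-1}\mu\rangle\le\int_0^\infty\min\{1/m,Ct^{-30}\}\,{\rm d}t\le Cm^{-29/30},
\]
so $(u_U-u_V)^2\le Cm^{-29/30}\cE_G(u)$. Hence, for large $x$ and $y$,
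\begin{equation}\label{eq_res}
(u(x)-u(y))^2\le C\left(m+s^{-1}m^{-29/30}\right)\langle u,Lu\rangle\le Cs^{-3/4}\langle u,Lu\rangle .
\end{equation}

For each pair $x\ne y$ at distance $j\le2\ell+1$, fix a deterministic geodesic $\gamma$ from $x$ to $y$. Let $w$ be the sum of $b_e$ over its closed edges, oriented along $\gamma$. If $x$ and $y$ are large, then \eqref{eq_res} and Cauchy--Schwarz on the open edges of $\gamma$ give $\langle w,L^{-1}w\rangle\le Cs^{-3/4}+2j$. Opening $\gamma$ adds at least $ww^{\sf T}/j$ to $L$. By the Sherman--Morrison formula,
\[
Z(\omega)-Z(\omega\cup\gamma)\ge\frac{\langle w,f\rangle^2}{j+\langle w,L^{-1}w\rangle}.
\]
For an open edge, the variational formula for $Z$ gives $(\nabla_ef)^2\le\Delta_e$. So for large $x$ and $y$,
\[
(f(x)-f(y))^2\le C^\ell s^{-3/4}\big(Z(\omega)-Z(\omega\cup\gamma)\big)+2j\sum_{e\in\gamma}\Delta_e .
\]
Open the edges of $\gamma$ one at a time. Each intermediate configuration has density at most $\kappa^{-j}$ with respect to the law of $\omega$, and therefore
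\[
\E\big[Z(\omega)-Z(\omega\cup\gamma)\big]\le\kappa^{-j}\sum_{e\in\gamma}\E\Delta_e .
\]
Each edge lies on at most $C^\ell$ of the geodesics. We conclude that
\begin{equation}\label{eq_S1}
\E S_1\le C^\ell s^{-3/4}\sum_{e\in E}\E\Delta_e .
\end{equation}

\textbf{Step 3: resampling around poor vertices.} We cannot use \eqref{eq_poor} directly, because $f$ might have a large gradient exactly where vertices are poor.

Decide whether $v$ is poor by exploring the cluster of each vertex of $B_\ell(v)$, stopping once $m$ vertices of that cluster are found. To make this invariant, fix such a procedure at one vertex $o$ and transport it by an independent uniform automorphism taking $o$ to $v$. Let $Q_v$ be the set of revealed edges, and let $Q_v^+$ be $Q_v$ together with the edges inside $B_{\ell+1}(v)$. Then $|Q_v^+|\le C^\ell m$.

Resample the edges of $Q_v$ to obtain $\omega'$, with corresponding $L'$ and $f'$. The configuration $\omega'$ has the law of $\omega$, and is independent of the record of the exploration. Testing $L(f-f')=(L'-L)f'$ against $f-f'$ gives
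\[
\cE_G(f-f')\le s^{-2}\sum_{e\in Q_v}(\nabla_ef')^2 .
\]
Thus the inner sum of $S_2$ at $v$ is at most $4s^{-2}\sum_{e\in Q_v^+}(\nabla_ef')^2$. By the independence,
\[
\E S_2\le4s^{-2}\sum_{e\in E}\E(\nabla_ef)^2\sum_{v\in V}\p(v\text{ is poor},\ e\in Q_v^+).
\]
The sum over $v$ is constant on each orbit of edges, and each orbit has at least $N/2$ edges. By \eqref{eq_poor} that sum is at most $2C^\ell ms^4$. Hence
\begin{equation}\label{eq_S2}
\E S_2\le C^\ell s\,\E\,\cE_G(f).
\end{equation}

Inserting \eqref{eq_S1} and \eqref{eq_S2} into \eqref{eq_split}, we find
\[
\E\,\cE_G(f)\le\tfrac12s^{-7/8}\sum_{e\in E}\E\Delta_e+\tfrac12\E\,\cE_G(f)+\tfrac12s^{-17/8},
\]
which rearranges to the claim.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm_background}]
Decrease $s_0$ so that $8s_0^{1/8}\le\eta$. Along the curve
\[
p'(s)=q+4\eta+8\big(s_0^{1/8}-s^{1/8}\big),
\]
Lemma \ref{lem_diff} says that $\frac{\rm d}{{\rm d}s}z(p'(s),s)\ge-s^{-17/8}$. Since $z$ decreases in its first argument,
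\[
z(p,s_*)\le z(q+4\eta,s_0)+s_*^{-9/8}\le T/s_0+T .
\]
From now on $s=s_*$ and $L=L_{G_p}+sL_G$. As $\varphi$ was arbitrary, we have $\|\E L^{-1}\|\le CT$.

Let $P=e^{-sTL_G}$ and $M=PL^{-1}P$. Since $L^{-1}\preceq s^{-1}L_G^{-1}$ and $(1-e^{-x})^2\le x$, we have $\|(I-P)L^{-1}(I-P)\|\le T$. Therefore $\|L^{-1}\|\le2\|M\|+2T$, while $\|\E M\|\le CT$. It remains to bound $\|M-\E M\|$.

We use the matrix Efron--Stein inequality \cite[Theorem 4.2]{PMT}. Let $M^{(e)}$ be $M$ with the edge $e$ resampled, and put $\mathcal V=\frac12\sum_e\E[(M-M^{(e)})^2\mid G_p]$. For integers $n\ge1$, the inequality states that
\begin{equation}\label{eq_ES}
\E\operatorname{tr}(M-\E M)^{2n}\le(4n-2)^n\,\E\operatorname{tr}\mathcal V^{\,n}.
\end{equation}

Let $v_e=L^{-1}b_e$. By the Sherman--Morrison formula, $M-M^{(e)}$ is a multiple of $(Pv_e)(Pv_e)^{\sf T}$. The coefficient has absolute value at most $2/s$, because $\langle b_e,v_e\rangle\le1/(1+s)$ when $e$ is open. Next,
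\[
\sum_ev_ev_e^{\sf T}=L^{-1}L_GL^{-1}\preceq s^{-2}T\,I .
\]
Finally, the semigroup $e^{-tL}$ is Markov with spectral gap at least $s/T$, so
\[
\|v_e\|_1\le\int_0^\infty\min\{2,\sqrt{2N}e^{-st/T}\}\,{\rm d}t\le C(T/s)\log N .
\]
As $v_e$ has mean zero, \eqref{eq_heat} gives $\|Pv_e\|^2\le C(sT)^{-30}\|v_e\|_1^2$. Altogether, in every configuration,
\[
\|\mathcal V\|\le Cs^{-6}T^3(sT)^{-30}\log^2N=C\log^2N .
\]
Taking $n=\lceil\log N\rceil$ in \eqref{eq_ES} gives $\E\|M-\E M\|\le C\log^{3/2}N=o(T)$. Markov's inequality completes the proof.
\end{proof}

\section{Random Walk on the Giant}

We now combine the two preceding sections. The estimates on cuts will show that, at strength $s_*$, the background costs too little to affect the slowest mode of the giant.

\begin{proof}[Proof of Theorem \ref{thm_layer}]
Condition on $\Gamma$. By Lemma \ref{lem_paths}, there is a union of disjoint paths $\Gamma'$ with the same components as $\Gamma$ and with $\cE_{\Gamma'}\le6\cE_\Gamma$. The graph $H=G_p\cup\Gamma'$ has the same components as $G_p\cup\Gamma$, and $\cE_H\le7\cE_{G_p\cup\Gamma}$. So it suffices to treat $H$, whose degrees are at most $d+2$.

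View $H$ as a layered graph with $a=q+4\eta$. We have $k_*=o(N)$, so by Proposition \ref{prop_cuts}(ii) its largest component is $\sK$ with high probability. We distinguish the two cases of Lemma \ref{lem_dich}.

\textbf{Case 1:} Suppose (A) holds. By \eqref{eq_standard}, Proposition \ref{prop_cuts}(ii) and \eqref{eq_diam}, with high probability
\[
\trel(\sK)\le C\left((\diam G)^2+k_*^2\right)\le C\left(\trel(G)+\log^{16}N\right).
\]

\textbf{Case 2:} Suppose (B) holds. Let $\rho$ be minimal with $|B_\rho|\ge\log^3N$, so that $|B_{2\rho+1}|\le|B_\rho|^3\le C\log^9N$.

First we check that the core meets every ball of radius $\rho$. The layer $\omega_0$ is itself a layered graph, with $a=q+\eta$. So with high probability its clusters other than $\sC_0$ have at most $k_*\le\log^2N$ vertices. If a ball of radius $\rho$ then misses $\sC_0$, the clusters meeting it have between $|B_\rho|$ and $k_*|B_\rho|$ vertices in total. By Proposition \ref{prop_cuts}(i) and \eqref{eq_B}, this has probability at most $Ce^{-c\log^2N}$ for each ball, and a union bound applies.

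We work on this event, together with the events of Proposition \ref{prop_cuts}(ii), (iii) and Theorem \ref{thm_background}. Call a pair $x,y\in\sK$ \emph{close} if $\operatorname{dist}(x,y)\le2\rho+1$. We claim that every $A\subset\sK$ satisfies
\begin{equation}\label{eq_pairs}
\#\{\text{close pairs }x\in A,\ y\in\sK\setminus A\}\le C|\partial_HA|\log^{19}N .
\end{equation}
Proposition \ref{prop_cuts}(iii) provides a set $S\supset A$ avoiding $\sC_0\setminus A$, and a set $S'\supset\sK\setminus A$ avoiding $\sC_0\cap A$. Both have boundary at most $C|\partial_HA|\log N$. Given a close pair, take a core vertex $v\in B_\rho(x)$. If $v\notin A$ then $S$ separates $x$ from $v$, and if $v\in A$ then $S'$ separates $y$ from $v$. In either case $B_{2\rho+1}(x)$ contains an edge of $\partial S\cup\partial S'$. Each such edge accounts for at most $|B_{2\rho+1}|^2$ pairs, which proves \eqref{eq_pairs}.

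Let $f$ be an eigenfunction on $\sK$ with mean zero, $\|f\|=1$ and $\cE_{\sK}(f)=\lambda=1/\trel(\sK)$. Put $\psi=f|f|$, and note that $(f(x)-f(y))^2\le2|\psi(x)-\psi(y)|$. Integrate \eqref{eq_pairs} over the level sets of $\psi$ and apply Cauchy--Schwarz:
\[
\sum_{x,y\text{ close}}(f(x)-f(y))^2\le C\log^{19}N\sum_{xy\in E(\sK)}|\psi(x)-\psi(y)|\le C\sqrt\lambda\,\log^{19}N .
\]

Extend $f$ to a function $g$ on $V$ by giving each vertex the value at a nearest vertex of $\sK$, which lies within distance $\rho$. Then $\cE_G(g)\le C\sqrt\lambda\log^{22}N$. Flatten $g$ on each cluster of $G_p$ outside $\sK$, and call the result $F$. These clusters have at most $\log^2N$ vertices, so Lemma \ref{lem_flat} gives
\[
\cE_G(F)\le C\sqrt\lambda\,\log^{26}N .
\]
Since $G_p\subset H$ and $F$ is constant on the clusters outside $\sK$, we also have $\cE_{G_p}(F)\le\lambda$. As $F=f$ on $\sK$, its distance from any constant is at least $1$. Theorem \ref{thm_background} now gives
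\[
1\le CT\left(\lambda+T^{-3/4}\sqrt\lambda\,\log^{26}N\right)\le C\left(T\lambda+\sqrt{T\lambda}\right),
\]
provided $\alpha\ge104$. Hence $T\lambda\ge c$, as required.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm_main}]
The upper bound is Theorem \ref{thm_layer} with $\Gamma$ empty.

For the lower bound, take an eigenfunction $u$ of $L_G$ with eigenvalue $1/\trel(G)$. Define the vector $F(x)=(u(\gamma x))_{\gamma\in\operatorname{Aut}G}$, scaled so that $|F(x)|=1$ for every $x$. Then
\[
\sum_xF(x)=0,\qquad\sum_{xy\in E}|F(x)-F(y)|^2=N/\trel(G).
\]
The first identity shows that $D_x=\{y:\langle F(x),F(y)\rangle\le\frac12\}$ has at least $N/3$ vertices, and $|F(x)-F(y)|\ge1$ for $y\in D_x$.

Apply Lemma \ref{lem_connect} to $D_x$ and $V$, and use the uniqueness in Theorem \ref{thm_EH}. This gives $|\sC_{\max}\cap D_x|\ge\theta N/3$ with probability $1-o(1)$, uniformly in $x$. By Markov's inequality, with high probability this holds for all but $o(N)$ vertices $x$. Applying the Poincar\'e inequality of $\sC_{\max}$ to each coordinate of $F$,
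\[
cN\le\frac1{2|\sC_{\max}|}\sum_{x,y\in\sC_{\max}}|F(x)-F(y)|^2\le\trel(\sC_{\max})\,\frac N{\trel(G)} .\qedhere
\]
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor_all}]
If $\diam G\le N/\log^\alpha N$, use Theorem \ref{thm_main} and $\trel(G)\ge1/(2d)$. Otherwise the lower bound still applies, and the trivial bound $\trel(\sC_{\max})\le N^2$ is enough because $\trel(G)\ge c(\diam G)^2/\log^2N$. The statement for mixing times follows from \eqref{eq_standard}.
\end{proof}

\begin{thebibliography}{99}\small
\bibitem{AG} M.~Aizenman and G.~Grimmett. Strict monotonicity for critical points in percolation and ferromagnetic models. \emph{J. Stat. Phys.} 63 (1991).
\bibitem{AF} D.~Aldous and J.~Fill. \emph{Reversible Markov Chains and Random Walks on Graphs}. Unfinished monograph, recompiled 2014.
\bibitem{AM} N.~Alon and V.~Milman. $\lambda_1$, isoperimetric inequalities for graphs, and superconcentrators. \emph{J. Combin. Theory B} 38 (1985).
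\bibitem{ADLZ} M.~Anastos, S.~Diskin, L.~Lichev and M.~Zhukovskii. Diameter and mixing time of the giant component in the percolated hypercube. arXiv:2510.13348.
\bibitem{BKW} I.~Benjamini, G.~Kozma and N.~Wormald. The mixing time of the giant component of a random graph. \emph{Random Structures Algorithms} 45 (2014).
\bibitem{BM} I.~Benjamini and E.~Mossel. On the mixing time of a simple random walk on the super critical percolation cluster. \emph{Probab. Theory Related Fields} 125 (2003).
\bibitem{CS} K.~Clarkson and P.~Shor. Applications of random sampling in computational geometry, II. \emph{Discrete Comput. Geom.} 4 (1989).
\bibitem{CSC} T.~Coulhon and L.~Saloff-Coste. Isop\'erim\'etrie pour les groupes et les vari\'et\'es. \emph{Rev. Mat. Iberoamericana} 9 (1993).
\bibitem{Cygan} M.~Cygan et al. \emph{Parameterized Algorithms}. Springer, 2015.
\bibitem{DERST} S.~Diskin, P.~Easo, R.~R.~Radhakrishnan, B.~Sudakov and V.~Tassion. Supercritical sharpness of percolation. arXiv:2603.03257.
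\bibitem{DKKM} S.~Diskin, M.~Kang, M.~Krivelevich and I.~Markbreit. Combinatorial properties of the giant under supercritical percolation. arXiv:2611.24606.
\bibitem{DK} S.~Diskin and M.~Krivelevich. Expansion in supercritical random subgraphs of expanders and its consequences. arXiv:2205.04852.
\bibitem{DLRSV} S.~Diskin, L.~Lichev, R.~R.~Radhakrishnan, B.~Sudakov and L.~Verhoeven. Anchored isoperimetry in percolation. arXiv:2610.38941.
\bibitem{DGRSY} H.~Duminil-Copin, S.~Goswami, A.~Raoufi, F.~Severo and A.~Yadin. Existence of phase transition for percolation using the Gaussian free field. \emph{Duke Math. J.} 169 (2020).
\bibitem{EH} P.~Easo and T.~Hutchcroft. Supercritical percolation on finite transitive graphs I: Uniqueness of the giant component. arXiv:2112.12778.
\bibitem{EH2} P.~Easo and T.~Hutchcroft. The critical percolation probability is local. arXiv:2310.10983.
\bibitem{Fer} J.~Fernley. Discursive voter models on the supercritical scale-free network. arXiv:2211.13537.
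\bibitem{FR} N.~Fountoulakis and B.~Reed. The evolution of the mixing rate. arXiv:math/0701474.
\bibitem{Fri} E.~Friedgut. Boolean functions with low average sensitivity depend on few coordinates. \emph{Combinatorica} 18 (1998).
\bibitem{Hut} T.~Hutchcroft. Locality of the critical probability for transitive graphs of exponential growth. \emph{Ann. Probab.} 48 (2020).
\bibitem{HT} T.~Hutchcroft and M.~Tointon. Non-triviality of the phase transition for percolation on finite transitive graphs. \emph{J. Eur. Math. Soc.}, doi:10.4171/JEMS/1453.
\bibitem{MR} P.~Mathieu and E.~Remy. Isoperimetry and heat kernel decay on percolation clusters. \emph{Ann. Probab.} 32 (2004).
\bibitem{OD} R.~O'Donnell. \emph{Analysis of Boolean Functions}. Cambridge University Press, 2014.
\bibitem{PMT} D.~Paulin, L.~Mackey and J.~Tropp. Efron--Stein inequalities for random matrices. \emph{Ann. Probab.} 44 (2016).
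\bibitem{Pete} G.~Pete. A note on percolation on $\mathbb{Z}^d$: isoperimetric profile via exponential cluster repulsion. arXiv:math/0702474.
\bibitem{SC} L.~Saloff-Coste. Lectures on finite Markov chains. \emph{Lecture Notes in Math.} 1665, Springer, 1997.
\bibitem{TT} R.~Tessera and M.~Tointon. A finitary structure theorem for vertex-transitive graphs of polynomial growth. \emph{Combinatorica} 41 (2021).
\end{thebibliography}

\appendix
\section{Appendix}

The proof of Lemma \ref{lem_connect} uses two published results, for percolation with a parameter $u\in[\kappa,1-\kappa]$.

The first is the junta theorem (\cite{Fri}; see also \cite[Section 10.3]{OD}). For all $I,\delta'>0$ there is $j=j(I,\delta',\kappa)$ with this property: if the expected number of pivotal edges for an event is at most $I$, then the event differs with probability at most $\delta'$ from an event depending on at most $j$ edges.

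The second is the two-ghost inequality \cite[Corollary 1.7]{Hut}, valid on unimodular transitive graphs and so on $G$. Let $S_{e,n}$ be the event that $e$ is closed and its endpoints lie in distinct clusters, each with at least $n$ vertices. Then $\p(S_{e,n})\le66d(\kappa n)^{-1/2}$.

\begin{proof}[Proof of Lemma \ref{lem_connect}]
Let $\mathcal A$ be the increasing event in the statement. By Russo's formula, at some $u\in[q,q+\eta]$ its expected number of pivotal edges is at most $1/\eta$. We work at this parameter. Take a set $J$ of at most $j$ edges and an event $\mathcal F$ depending on $J$ with $\p(\mathcal A\triangle\mathcal F)\le\delta'$. Let $\mathcal A_0\subset\mathcal A$ be the event that $\mathcal A$ holds after all edges of $J$ are closed. It is independent of $\mathcal F$, so $\p(\mathcal A_0)\p(\mathcal F^c)\le\delta'$. It suffices to show that $\p(\mathcal A_0)\ge\tau^2/8$, since then $\p(\mathcal A^c)\le\delta'(1+8/\tau^2)$ and $\delta'$ is arbitrary.

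By Theorem \ref{thm_EH}, the cluster of a fixed vertex contains a proportion $\tau/2=2\theta$ of $U$ with probability at least $\tau/2$. The same holds for $W$. By Harris' inequality, both happen with probability at least $\tau^2/4$.

Let $\mathcal B$ be the event that, for some assignment of states to $J$ and some $e\in J$, the event $S_{e,n}$ occurs. It depends only on edges outside $J$, so
\[
\kappa^j\,\p(\mathcal B)\le66jd(\kappa n)^{-1/2}.
\]
Choose $n$ so that $\p(\mathcal B)\le\tau^2/8$. Outside $\mathcal B$, close the edges of $J$ one at a time. Whenever the cluster we are following splits, one part has fewer than $n$ vertices, and we follow the other. We lose at most $jn$ vertices in all. If $\theta r\ge jn$, this shows that $\p(\mathcal A_0)\ge\tau^2/4-\tau^2/8$.
\end{proof}

The next proof is the exploration of \cite{DERST}, with Lemma \ref{lem_connect} in place of connection to infinity.

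\begin{proof}[Proof of Lemma \ref{lem_touch}]
Define $\beta$ by $1-\eta=(1-a)^\beta$, so that $c\le\beta\le1$. Choose $\delta$ with $1-3\delta^{\beta/2}\ge e^{-\eta/4}$ for all permitted $a$, and take $r$ from Lemma \ref{lem_connect}. Choose $n$ with $(1-\eta^{2r})^n\le\delta$, and put $b=2+2rnd^{r+2}$. Note that $|A|\ge b/d\ge r$.

For $v\notin A$, fix a connected set $U_v\ni v$ of $r$ vertices in $G-A$. If the component of $v$ in $G-A$ is smaller, let $U_v$ be that component.

We construct sets $R=R_0\subset R_1\subset\cdots\subset K$, stopping once $e(A,R_i)\ge t$. At stage $i$, the following states are still unrevealed: those of $\omega_0$ on edges not meeting $R_i$; those of $\xi$ on edges not contained in $R_i$; and those of $\zeta$ on edges not contained in a set $D$ of used vertices. We show that, given the past, a stage increases $e(A,R_i)$ with probability at least $e^{-\eta/4}$ and adds at most $2rn$ vertices to $D$. At most $t$ stages are needed, so this proves the lemma.

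Let $M$ be the set of neighbours of $A$ outside $A\cup R_i$. In an auxiliary copy of $G_a$, say that $v$ has \emph{type $A$} if $U_v\setminus R_i$ is joined to $M$ in $G-A-R_i$ with probability at least $1-\sqrt\delta$. Say that it has \emph{type $R$} if $U_v$ is joined to $R_i$ in $G-A$ with probability at least $1-\sqrt\delta$.

One of these two connections occurs whenever $U_v$ is joined to $A$, which has probability at least $1-\delta$ if $|U_v|=r$. If $|U_v|<r$, then $U_v$ already meets $M\cup R_i$. By Harris' inequality, every vertex outside $A$ therefore has at least one type. Vertices of $R_i$ have type $R$, and vertices of $M$ have type $A$.

There is a path in $G-A$ from $R_i$ to $M$ which stays at distance more than $r$ from $D$. Otherwise $A$ would be separated from $R$ by the edges between $A$ and $R_i$ together with the edges meeting the $r$-neighbourhood of $D$. These number at most $t+d^{r+2}\cdot2rnt<bt$, a contradiction.

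On this path there are equal or adjacent vertices $u$ of type $R$ and $v$ of type $A$. The \emph{seed} $U_u\cup U_v$ is connected, has at most $2r$ vertices, and avoids $D$. Add it to $D$ and repeat, until we have $n$ disjoint seeds. Reveal $\zeta$ inside them. With probability at least $1-\delta$, one of them, say $U$, is connected in $\zeta$.

Now reveal the set $W$ of vertices joined to $U\setminus R_i$ by $\omega_0$ in $G-A-R_i$, and reveal $\xi$ on the edges between $W$ and $R_i$. Since $U$ contains $U_v$, the set $W$ meets $M$ with probability at least $1-\sqrt\delta$. If $U$ meets $R_i$, then $W\subset K$ already. Otherwise, since $U$ contains $U_u$, we have $\E(1-a)^{e(W,R_i)}\le\sqrt\delta$. By Jensen's inequality, the probability that $\xi$ has no edge between $W$ and $R_i$ is then
\[
\E(1-\eta)^{e(W,R_i)}\le\delta^{\beta/2}.
\]
So, with probability at least $1-3\delta^{\beta/2}$, the set $R_{i+1}=R_i\cup W$ lies in $K$ and has more edges to $A$ than $R_i$ does. The required states remain unrevealed.
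\end{proof}

For Lemma \ref{lem_dich} we use the persistence of polynomial growth, from Tessera and Tointon \cite{TT}. There are $r_0$ and $C_1$, depending at most on $d$, such that if $|B_{r_1}|\le r_1^{60}$ for some $r_1\ge r_0$, then $|B_{2r}|\le C_1|B_r|$ for every $r\ge r_1$.

\begin{proof}[Proof of Lemma \ref{lem_dich}]
Write $D=\diam G$, which tends to infinity with $N$. If $|B_r|>r^{60}$ for all $r_0\le r\le D/4$, then (B) holds. Otherwise let $r_1$ be the least radius in this range at which the inequality fails.

Doubling gives $|B_{\lfloor D/4\rfloor}|\ge cN$. Take two vertices at distance $D$, and use the distance from one of them as a test function. Its values on the balls of radius $\lfloor D/4\rfloor$ about the two vertices differ by at least $D/2$, so $\trel(G)\ge cD^2$.

If $D\le\log^6N$, then $k_*\le CD\log N\le\log^8N$. Otherwise put $r=\lfloor D/\log^2N\rfloor$. When $r<r_1$ we have $|B_r|>r^{60}$. When $r\ge r_1$, doubling gives $|B_r|\ge N/\log^{C_2}N$ for some $C_2=C_2(d)$. In both cases $|B_r|\ge D\log^2N$, provided $\alpha\ge C_2+2$.

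Let $D\le|S|\le N/2$. Apply \eqref{eq_csc} with radius $r$ if $|S|\le|B_r|/2$, and with radius $D$ otherwise. This gives $|\partial S|\ge\frac18\log^2N$. Hence $\Phi(D)>C_*\log N$ for large $N$, and $k_*<D$.
\end{proof}

The last lemma is the classical ordering which shows that the cube of a tree has a Hamilton path.

\begin{lemma}\label{lem_paths}
For every finite graph $\Gamma$ there is a union of disjoint paths $\Gamma'$, with the same components, such that $\cE_{\Gamma'}\le6\cE_\Gamma$.
\end{lemma}

\begin{proof}
Take a rooted spanning tree of each component and follow its depth-first tour. Record a vertex of even depth at its first visit and a vertex of odd depth at its last visit. Join consecutively recorded vertices.

At each odd time, either the current vertex is recorded or the tour moves to a new child, which is recorded. So consecutive records are at most three steps apart. The tour crosses each edge of the tree twice, and Cauchy--Schwarz gives the factor $6$.
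\end{proof}

\end{document}
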